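\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{clm}{Claim}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\jj}{\mathsf{j}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\gr}{\mathrm{gr}}

\title{Random Delaunay triangulations and the Brownian sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the model of David and Eynard, $n$ points are placed on the sphere so that the intersection angles of the circumcircles of their Delaunay triangulation are uniformly distributed. Equivalently, one chooses a convex ideal hyperbolic polyhedron with uniform dihedral angles. We prove that this triangulation, with its graph distance divided by a constant times $n^{1/4}$, converges to the Brownian sphere. The dual Voronoi graph has the same limit for any edge lengths that are a function of the angles and comparable to them. When the lengths are the angles themselves, we compute the scaling constant.
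\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Motivation}

The Brownian sphere is the scaling limit of uniform triangulations and quadrangulations \cite{LG13,Mie}, and of many other families of planar maps. Such maps come with no preferred drawing. David and Eynard \cite{DE} proposed a model of two-dimensional gravity that is drawn on the sphere from the outset: the Delaunay triangulation of a M\"obius invariant point process, in which each combinatorial triangulation is weighted by the volume of a polytope of angles. They conjectured that this model belongs to the universality class of pure gravity.

Charbonnier, David and Eynard \cite{CDE} confirmed this for topological observables, by identifying the law of the points with the Weil--Petersson measure. They also raised the question of the continuum limit of the discrete metric spaces attached to the model, such as the Voronoi graph with lengths on its edges \cite[Section~4.1]{CDE}. The present paper answers this question for the triangulation itself and for a class of such lengths.

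The closest result is due to Budd and Curien \cite{BC}. They proved that a Weil--Petersson hyperbolic sphere with $n$ cusps converges to the Brownian sphere for its \emph{hyperbolic} metric. The triangulation is recovered from that surface only through a global construction, its realization as a convex polyhedron in $\mathbb H^3$, and their theorem does not control its graph distance. We do not use their theorem.

\subsection{Random Delaunay triangulations}\label{sec:model}

Take $n\ge4$ labeled points in general position on the sphere. Their Delaunay triangulation is the skeleton of their convex hull, and its dual, the \emph{Voronoi graph}, is a cubic map with $n$ faces. Each edge $e$ carries the angle $\theta_e\in(0,\pi)$ between the circumcircles of the two adjacent triangles. This is also the exterior dihedral angle of the ideal polyhedron spanned by the points. We give the dual edge the \emph{length} $\ell_e=\theta_e/2\pi$.

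Let $\mathcal R_n$ be the set of cubic planar maps with faces labeled $1,\dots,n$ and positive edge lengths, in which every face has perimeter $1$ and every simple cycle that does not bound a face has length larger than $1$. These maps are $3$-connected, since a cut of one or two edges would expose two cycles of total length less than $2$. By Rivin's theorem \cite{Riv94,Riv96}, they are exactly the Voronoi graphs just described, and each determines its points up to a M\"obius transformation.

We let $M_n$ be a random element of $\mathcal R_n$ with law proportional to the measure given, on each combinatorial type, by
\begin{equation}\label{eq:measure}
\prod_e\dd\ell_e\prod_f\delta_0\Big(\sum_{e\in f}\ell_e-1\Big).
\end{equation}
Its dual $T_n$ is the \emph{random Delaunay triangulation} of \cite{DE,CDE}. We identify the vertices of $T_n$ with the faces of $M_n$.

\subsection{Main results}

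Let $d_\gr$ be the graph distance and $\mu_n$ the uniform probability measure on the vertex set $V(T_n)$. The Brownian sphere $(\mathbf S,D^*,\mu)$ is defined in Section~\ref{sec:sphere}.

\begin{thm}\label{thm:main}
There is a constant $c_\gr\in(0,\infty)$ such that
\[
\Big(V(T_n),\frac{d_\gr}{c_\gr\,n^{1/4}},\mu_n\Big)\xrightarrow[n\to\infty]{(d)}(\mathbf S,D^*,\mu)
\]
for the Gromov--Hausdorff--Prokhorov topology.
\end{thm}

Let $w:(0,\pi)\to(0,\infty)$ be measurable, with $w(\theta)/\theta$ bounded away from $0$ and $\infty$. Examples are $w(\theta)=\theta$ and $w(\theta)=2\sin(\theta/2)$. We write $d_w$ for the path metric on $M_n$ in which the edge $e$ is a segment of length $w(\theta_e)$.

\begin{thm}\label{thm:vor}
There is a constant $c_w\in(0,\infty)$ such that $(M_n,d_w/(c_wn^{1/4}))$ converges in distribution to $(\mathbf S,D^*)$ for the Gromov--Hausdorff topology. Moreover,
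\[
n^{-1/4}\sup\Big|\frac{d_w(p,q)}{c_w}-\frac{d_\gr(f,g)}{c_\gr}\Big|\longrightarrow0
\]
in probability, the supremum being over faces $f,g$ and points $p,q$ on their respective boundaries. For $w(\theta)=\theta$, one has $c_w=2\pi/\sqrt{3\jj}$, where $\jj=2.4048\ldots$ is the first positive zero of the Bessel function $J_0$.
\end{thm}

We do not compute the other constants, and we do not treat lengths $w$ that blow up as $\theta\to\pi$.

\subsection{Comments on the proof and organization}

Section~\ref{sec:bij} encodes $M_n$ by a binary metric tree. The encoding is a continuous relative of the closure bijections of \cite{PS,FPS} and of the decompositions of maps without short cycles in \cite{BF,BG}. Up to a change of variables, our trees are those that describe the cut locus of a hyperbolic surface in \cite{BC,BMZ}, but they play another role here and carry other labels. Section~\ref{sec:enc} gives their scaling limit; as in \cite{BC}, we cut them into pieces to get a single-type branching process. Section~\ref{sec:slices} introduces slices. Section~\ref{sec:angle} treats $w(\theta)=\theta$ by adapting the study of leftmost paths by Addario-Berry and Albenque \cite{ABA} and using Le Gall's re-rooting argument \cite[Section~8]{LG13}.

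The other distances cannot be read from the labels. Curien and Le Gall \cite{CLG} proved that local changes of the distance on uniform triangulations only affect the scaling constant, and their method was extended in \cite{Car,Leh,AFL}. It relies on a skeleton decomposition, which we do not have for $M_n$. Instead, Section~\ref{sec:lln} proves a law of large numbers for the distance across a slice, using only the branching property. Section~\ref{sec:proof} transfers it to the sphere by cutting a geodesic into finitely many pieces that lie in slices, in the spirit of \cite{LG13} and \cite[Section~5]{BM}.

Throughout, $C$ is a constant that may change from line to line and may depend on $w$.

\section{Definition of the Brownian sphere}\label{sec:sphere}

Let $\ee$ be a normalized Brownian excursion. Given $\ee$, let $Z$ be the centered continuous Gaussian process with covariance $\min_{[s,t]}\ee$. We view time as the circle $\R/\Z$. Write $s\sim t$ when $s$ and $t$ code the same point of the tree coded by $\ee$, and call $s$ a \emph{leaf time} if it is alone in its class. Set
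\[
D^\circ(s,t)=Z_s+Z_t-2\max\Big(\min_{[s,t]}Z,\min_{[t,s]}Z\Big),
\]
and let $D^*$ be the largest pseudo-metric that is at most $D^\circ$ and vanishes on $\sim$. Then $\mathbf S$ is the quotient by $\{D^*=0\}$, and $\mu$ is the image of Lebesgue measure. We use the following facts.
\begin{itemize}
\item[(B1)] Almost surely, $Z$ reaches its minimum $Z_*$ at a unique time $s_*$, and $D^*(s,s_*)=Z_s-Z_*$ for all $s$ \cite{LG07}.
\item[(B2)] Almost surely, $D^*(s,t)=0$ if and only if $s\sim t$ or $D^\circ(s,t)=0$ \cite{LG07}, and every time of one-sided local minimum of $Z$ is a leaf time \cite[Lemma~3.2]{LGP}.
\item[(B3)] If $U_1,U_2$ are independent uniform times, independent of $(\ee,Z)$, then $D^*(U_1,U_2)$ and $D^*(U_1,s_*)$ have the same law \cite{LG13}.
\end{itemize}
For a time $s$ and $x\in[Z_*,Z_s]$, the first time after $s$ and the last time before $s$ at which $Z=x$ project to the same point of $\mathbf S$. We denote this point by $\gamma_s(x)$.

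\section{A bijection with balanced trees}\label{sec:bij}

\subsection{Angle structures}

Let $M\in\mathcal R_n$. We draw the face $n$ as the unbounded face and call its boundary $O$. Vertices and edges that are not on $O$ are \emph{inner}. Since $M$ is $3$-connected, $O$ has no chord and the inner vertices induce a connected graph.

An \emph{angle structure} assigns a number $\alpha\ge0$ to each half of each inner edge. We require that $\alpha=0$ at the vertices of $O$, that the three angles at an inner vertex add up to $1$, and that the two angles of an inner edge $e$ satisfy
\begin{equation}\label{eq:edge}
\alpha+\alpha'=1-2\ell_e.
\end{equation}
Such a structure exists. Indeed, realize $M$ by $n$ points and send the last one to infinity. Inner vertices become Euclidean triangles, and we let $\pi\alpha$ be the angle opposite to the side dual to the half-edge.

Write $|\cdot|$ for length. At a vertex through which a path passes, the \emph{third half-edge} is the one that the path does not use.

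\begin{lmm}\label{lem:GB}
Consider a cubic map with faces of perimeter $1$ and an angle structure.
\begin{itemize}
\item[(i)] For a simple cycle $\Gamma$, the angles of the third half-edges that point inside $\Gamma$ add up to $|\Gamma|-1$.
\item[(ii)] For a simple path $\gamma$ of inner edges, with angles $\alpha,\alpha'$ at its two ends, the angles of all third half-edges add up to $2|\gamma|-1+\alpha+\alpha'$.
\end{itemize}
\end{lmm}

\begin{proof}
Suppose that there are $V$ vertices and $E$ edges strictly inside $\Gamma$, hence $1+E-V$ faces, and let $\Sigma$ be the sum in (i). Adding the perimeters of these faces and using \eqref{eq:edge} gives $1+E-V=|\Gamma|+E-V-\Sigma$. For (ii), add \eqref{eq:edge} along $\gamma$.
\end{proof}

\subsection{Balanced trees and their closure}

Let $N=n-1$. A \emph{balanced tree} is a plane tree with $N$ leaves whose other vertices, the \emph{branch points}, have degree $3$. It has positive edge lengths, and angles that vanish at the leaves, are positive with sum $1$ at each branch point, and satisfy \eqref{eq:edge}. Two angles per branch point provide $2n-6$ coordinates, and we use Lebesgue measure in these coordinates.

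A point inside an edge cuts the tree into two \emph{sides}. The \emph{charge} of a side is its number of leaves minus twice its length. By induction from the leaves, the angle of a half-edge at a branch point is the charge of the part of the tree beyond it. Hence every side has charge in $(0,1)$, and opposite sides have charges adding up to $1$.

Walk around the tree at unit speed, and let $p(t)$, $t\in\R$, be the point visited at time $t$. The period is $N-1$. Let $X$ be a right-continuous function that decreases at unit speed and jumps by $+1$ at each leaf. Its increment over the contour of a side is the charge of that side, and $X(t+N-1)=X(t)+1$. The \emph{level} of a leaf visited at time $t$ is $X(t-)$. A time $t\ge s$ is a \emph{record after $s$} if $X(t-)\le X(r)$ for all $r\in[s,t)$.

The \emph{closure} of the tree is defined as follows. For a leaf visited at time $t$, let $\hat t$ be the first later time at which $X$ returns to $X(t-)$. If $\hat t<\infty$, we glue the leaf to $p(\hat t\,)$, on the side visited at time $\hat t$, and say that it \emph{lands} there. These gluings do not cross. The remaining leaves have increasing levels, and we attach them to a surrounding circle $O$ of length $1$, at the positions given by their levels modulo $1$.

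Each leaf then has a face, bounded by the points visited at the records after $t$ up to time $\hat t$, together with an arc of $O$ if $\hat t=\infty$. This face has perimeter $1$.

\begin{prp}\label{prp:bij}
Up to null sets, closure is a bijection from the balanced trees with leaves labeled $1,\dots,N$ onto $\mathcal R_n$. It sends normalized Lebesgue measure to the law of $M_n$.
\end{prp}

\begin{proof}
The closure of almost every tree is cubic, because the other outcomes depend on fewer than $2n-6$ parameters. At a landing point, give angle $0$ to the arriving leaf and give the other two half-edges the charges of their sides. This defines an angle structure whose zeros are exactly the leaves. By Lemma~\ref{lem:GB}, every simple cycle $\Gamma$ has length at least $1$, with equality only if all the half-edges pointing inside are leaves. As the tree is connected, such a cycle surrounds either nothing or the whole tree. So the closure is in $\mathcal R_n$.

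Conversely, let $M\in\mathcal R_n$, with an angle structure $\alpha_0$. If a half-edge $\vec e$ is detached from its vertex to form a leaf, the contour arrives at this leaf along one adjacent face $f^-(\vec e\,)$ and departs along the other, $f^+(\vec e\,)$. Two angle structures differ by a divergence-free flow on the graph of inner vertices. Hence the angle structures are the nonnegative functions
\[
\alpha(\vec e\,)=\alpha_0(\vec e\,)+\phi(f^-(\vec e\,))-\phi(f^+(\vec e\,)),
\]
where $\phi$ is a function on faces that vanishes on the set $F_0$ of faces touching $O$. View $\vec e$ as a step of cost $\alpha_0(\vec e\,)$ from $f^-$ to $f^+$. As for planar flows \cite{KNK}, there is exactly one angle structure for which every face can be reached from $F_0$ by steps with $\alpha=0$: it is given by letting $\phi(f)$ be the least cost of a path from $F_0$ to $f$.

For this structure, choose an arborescence of such steps, with one step entering each face outside $F_0$. Detach the corresponding half-edges, delete $O$, and erase the vertices of degree $2$. No vertex loses two half-edges, since an angle $1$ would contradict \eqref{eq:edge}. By planar duality, we get a tree with one leaf per bounded face. It is balanced, except that some angles at branch points might vanish.

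Its closure is $M$. Indeed, the boundary of a face outside $F_0$ is the part of the contour between its leaf and the place where this leaf was detached, minus the corresponding intervals of its children in the arborescence. By induction from the ends of the arborescence, $X$ stays above its initial value on each child interval and returns to it at the end. Since the perimeter is $1$, the leaf lands at the right place. For a bounded face of $F_0$, the same argument shows that the next leaf on $O$ has a level higher by the length of the edge of $O$ between them.

This opening is injective and piecewise linear, so vanishing angles at branch points occur only for a null set of maps. It inverts closure, because the zeros of the angle structure of a closure already form such an arborescence.

Finally, for an integer $k$, the lengths of $M$ are in $\frac1{2k}\Z$ if and only if the angles of the tree are in $\frac1k\Z$. For every combinatorial type, the perimeter map $\Z^{3n-6}\to\Z^n$ has the same image, the vectors of even sum, since the dual graph is connected and contains a triangle. Counting lattice points and letting $k\to\infty$ therefore identifies \eqref{eq:measure} with a multiple of Lebesgue measure on trees.
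\end{proof}

From now on, $M_n$ is the closure of a uniform balanced tree.

\section{Convergence of the encoding processes}\label{sec:enc}

\subsection{Branching structure}

We root a side at the point where it was cut. The \emph{type} of a point is the charge of the part above it. Going up, the type increases at speed $2$, splits additively at branch points, and equals $1$ at the leaves. The \emph{label} of a point is the average of the values of $X$ just before and just after the contour of the part above it. It is constant along edges and within $1/2$ of $X$. At a branch point, the first child edge has the label of the parent minus half the type of the second, and the second has the label of the parent plus half the type of the first. We give the root the label $0$, which fixes $X$, and we call $h=-\inf X$ the \emph{depth}.

Let $U(u)$ be the volume of the sides of charge $u$, with a weight $z$ per leaf. Then
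\begin{equation}\label{eq:U}
U(u)=z+\int_u^1\dd v\int_0^vU(a)U(v-a)\,\dd a .
\end{equation}
This has a unique solution as a power series in $z$. Taking the Laplace transform of $U'=-U*U$, with $U(0)=\rho^2/4$, gives $\widehat U(s)=(\sqrt{s^2+\rho^2}-s)/2$, that is,
\begin{equation}\label{eq:bessel}
U(u)=\frac{\rho J_1(\rho u)}{2u},\qquad z=\frac{\rho J_1(\rho)}2,\qquad\frac{\partial U}{\partial\rho}=\frac\rho2J_0(\rho u).
\end{equation}
By Pringsheim's theorem, the radius of convergence $z_c$ corresponds to $\rho=\jj$, and $1-z/z_c\sim(\jj-\rho)^2/2$. At $z_c$, we have $z_c\le U\le\jj^2/4$.

Normalizing at $z_c$ gives a law $\P_u$ on trees with root type $u\in[0,1)$. We also write $\P^v$ for the law of the tree above a branch point of type $v$. Under all these laws, the trees above the children of a branch point are independent given their types.

Call a point of type $1/2$ inside an edge a \emph{half-point}. The bounds on $U$ have the following consequence.
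\begin{itemize}
\item[(R)] Under $\P^v$, with probability bounded below uniformly in $v$, one child edge ends at a leaf and the other contains a half-point. Given this, the tree above the half-point has law $\P_{1/2}$.
\end{itemize}

Cutting at the half-points splits the tree into blocks. Within a block, all the ancestors of a leaf have type at least $1/2$, so a block contains at most one leaf. A half-point is a \emph{node} if the block above it contains a leaf. Cutting at the nodes only, we get above each node a piece with exactly one leaf. The nodes thus form a Galton--Watson tree. A piece with $k$ child nodes has $2k+1$ edges, so $X$ varies by $O(k+1)$ on it.

\begin{lmm}\label{lem:GW}
The offspring law of the nodes is critical and aperiodic, and has an exponential moment. Under $\P_u$ and $\P^v$, the number of nodes with no node below them has an exponential moment, uniformly in $u$ and $v$.
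\end{lmm}

\begin{proof}
Stop the trees at their first half-points above the root, and give each of these a weight $y$. Let $y_c$ be the value of $U(1/2)$ at $z_c$. For root types $u<1/2$, the generating function is given by the first formula of \eqref{eq:bessel}, with $y=\rho J_1(\rho/2)$. It converges as long as $\rho<2\jj$, hence beyond $y_c$.

For types $u\ge1/2$, at most one child has type above $1/2$. So the generating function $W$ solves a linear equation $W=z+g_y+\mathcal K_yW$, where $g_y\ge0$ and the kernel $\mathcal K_y\ge0$ are bounded and continuous in $y$. At $(z_c,y_c)$, we have $W=U$, so that $\mathcal K_{y_c}U\le U-z_c\le(1-\eps)U$ for some $\eps>0$. Therefore $W$ also remains bounded slightly beyond $y_c$.

Write $W(1/2)=zA(y)+B(y)$. Then $y=U(1/2)$ solves $y=zA(y)+B(y)$. Differentiating in $z<z_c$ gives $z_cA'(y_c)+B'(y_c)\le1$, so $B'(y_c)<1$. Thus $x=y-B(y)$ inverts to a series $y=Y(x)$ with nonnegative coefficients, which converges beyond $x_c=y_c-B(y_c)$. Here $x$ is the generating function of trees rooted at a node, and $x=zA(Y(x))$. The offspring generating function is proportional to $A(Y(x_c\,\cdot))$. It has mean $1$ because $\dd y/\dd z\to\infty$ at $z_c$, and it charges $0$ and $1$. Substituting $y=Y(x)$ in the stopped generating functions gives the last claim.
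\end{proof}

\subsection{The invariance principle}

Let $\sigma^2$ be the offspring variance. Reflection preserves the law of a piece and negates labels. So the sum of the label increments from a node to its children has mean $0$. The sum of their squares has a mean $\tau^2\in(0,\infty)$.

We apply \cite[Theorem~1.1]{ADGM}. Its hypotheses are this centering, a finite third moment for the offspring, and a tail $o(y^{-4})$ for the largest increment at a vertex. It states that, given that there are $k$ nodes, their contour process times $\sigma/(2\sqrt k)$ and their label process divided by $\beta k^{1/4}$ converge jointly and uniformly in law to $(\ee,Z)$, where $\beta^2=2\tau^2/\sigma$.

Rooted at leaf $1$, the uniform balanced tree has law $\P_0$ conditioned on having $N-1$ nodes. A Galton--Watson tree of nodes has size $k$ with probability $\sim Ck^{-3/2}$. By Lemma~\ref{lem:GW}, the conditioning thus has probability of order $n^{-3/2}$, and one tree of nodes contains all of them but a tight number.

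Parametrize the contour by $\R/\Z$ so that visits to nodes are equally spaced. Let $p_n(s)$ be the point visited at time $s$, let $Z_n(s)$ be the value of $X/(\beta n^{1/4})$, and let $\ee_n(s)$ be $\sigma/(2\sqrt n)$ times the number of nodes below $p_n(s)$. Pieces have size $O(\log n)$ with high probability, so
\begin{equation}\label{eq:snake}
(\ee_n,Z_n)\xrightarrow[n\to\infty]{(d)}(\ee,Z)\qquad\text{uniformly.}
\end{equation}
Each leaf is visited between the two visits to its node, and these are $o(1)$ apart for all but $o(n)$ nodes. Hence the empirical measure of the times of the leaves tends to Lebesgue measure.

\begin{lmm}\label{lem:beta}
We have $\beta^2=1/(3\jj)$.
\end{lmm}

\begin{proof}
For $z<z_c$, mark a leaf and weight it by $e^{i\xi m}$, where $m$ is its label. By the decomposition behind \eqref{eq:U}, the generating function is $z\varphi(u)/\varphi(1)$, where $\varphi(0)=1$ and
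\[
\varphi'(v)=-2\int_0^v\varphi(a)\,U(v-a)\cos\frac{\xi(v-a)}2\,\dd a .
\]
The Laplace transform of $\varphi$ is $2/\big(\sqrt{(s+i\xi/2)^2+\rho^2}+\sqrt{(s-i\xi/2)^2+\rho^2}\big)$. Expanding in $\xi$ gives $\varphi(1)=J_0(\rho)+\xi^2J_2(\rho)/24+O(\xi^4)$. With $\lambda=1-z/z_c\to0$, the mean of $m^2$ for $u=0$ is therefore
\[
\frac{J_2(\rho)}{12J_0(\rho)}\sim\frac1{6\jj\sqrt{2\lambda}} .
\]
On the other hand, the generation of the marked node is geometric with ratio $z(A\circ Y)'(x)=1-(\sigma+o(1))\sqrt{2\lambda}$. The label increments along its lineage are independent and centered, with variance tending to $\tau^2$. So the same mean is asymptotic to $\beta^2/(2\sqrt{2\lambda})$.
\end{proof}

Let $\mathcal P$ be the family consisting of $\P_{1/2}$ and all the laws $\P^v$.

\begin{lmm}\label{lem:tail}
Uniformly over $\P\in\mathcal P$, the quantity $r^2\,\P(h\ge r)$ converges as $r\to\infty$. The limits are bounded away from $0$ and $\infty$.
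\end{lmm}

\begin{proof}
First root the tree at a node. Let $g(r)$ be the probability that $h\ge r$, and let $H$ be the number of generations. Suppose that $h\ge r$ and $H\le\eps r^2$. Unless some piece has size of order $r$, which has probability $o(r^{-2})$, there is a node that is the first of its lineage with label below $-r/2$ and whose subtree has depth at least $r/4$. By the many-to-one formula, the expected number of such first nodes is the probability that a centered walk with step variance $\tau^2$ passes $-r/2$ within $\eps r^2$ steps. Kolmogorov's inequality gives
\[
\P(h\ge r,\ H\le\eps r^2)\le C\eps\,g(r/4)+o(r^{-2}).
\]
Since $\P(H>\eps r^2)\le C/(\eps r^2)$, a small fixed $\eps$ shows that $r^2g(r)$ is bounded. The last display is then $O(\eps r^{-2})$.

Given that there are $k$ nodes, $H/\sqrt k$ has uniformly sub-Gaussian tails \cite{ADJ}. It follows that the trees with fewer than $\eta r^4$ nodes contribute to $r^2g(r)$ an amount that is arbitrarily small with $\eta$. For the others, we sum over $k$ using the invariance principle and the size asymptotics. Thus $r^2g(r)$ has a positive finite limit.

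For $\P\in\mathcal P$, Lemma~\ref{lem:GW} shows that $\P(h\ge r)/g(r)$ tends uniformly to the mean number of nodes with no node below them. This mean is bounded above, and bounded below by (R).
\end{proof}

\section{Slices}\label{sec:slices}

\subsection{Definitions}

Let $d$ be the path metric on $M_n$ for the lengths $\ell$. We treat two kinds of distance $\delta$ between points of the graph $M_n$ at once.
\begin{itemize}
\item[(V)] $\delta=d_w$. We choose $K\ge1$ with $\ell/K\le w(2\pi\ell)\le K\ell$.
\item[(D)] $\delta(p,q)$ is the least $k$ for which there are points $p=q_0,\dots,q_k=q$ with any two consecutive ones on a common face. We take $K=1$. Since $M_n$ is cubic, $\delta$ is within $2$ of the distance $d_\gr$ between faces containing $p$ and $q$.
\end{itemize}
In both cases $d\le K\delta$. A \emph{$\delta$-geodesic} is an optimal path in case (V) and an optimal sequence in case (D).

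Let $S$ be a side, or the tree above a branch point of a side, with its contour starting at time $0$. A leaf of $S$ is \emph{closed} if it lands during the contour of $S$, and \emph{open} otherwise. The \emph{slice} of $S$, still denoted by $S$, is obtained by gluing the closed leaves. A point is \emph{exposed} if it is visited at a record after $0$. Leaves from outside $S$ can land in $S$ only at exposed points. Let $\partial S$ consist of the exposed points and the points of $S$ on faces of open leaves.

We define a distance $\delta_S$ that depends only on $S$. In case (V), an edge of $M_n$ through a non-exposed point of $S$ is an edge of the slice and keeps its $d_w$-length, while exposed edges get $K$ times their length $\ell$. In case (D), we use only the parts of the faces of the leaves of $S$ that are traced during the contour of $S$. These cover $S$, since the second visit to a point of an edge is not a record after $0$. Two properties follow directly.
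\begin{itemize}
\item[(M)] If $S\subset S'$, then $\delta\le\delta_{S'}\le\delta_S$ on $S$.
\item[(L)] A $\delta$-geodesic started in $S\setminus\partial S$ stays in $S$, and has the same length for $\delta_S$, until it reaches $\partial S$.
\end{itemize}

For $r\in[-1,h]$, let $p_r^+$ and $p_r^-$ be the points visited at the first and the last time when $X$ or its left limit is at most $-r$. We call them \emph{record points}. Both are the root for $r=-1$, and both are the lowest leaf for $r=h$. The points $p^+_r$ trace the exposed path. The points $p^-_r$ are the root and the open leaves, and consecutive ones lie on a common face, so they are at $\delta_S$-distance at most $K$. Each point of $\partial S$ is within $\delta_S$-distance $K$ of a record point whose label differs by $O(1)$.

\subsection{A priori bounds}

For an integer $k\ge-1$, let $Y_k$ be the larger of the $\delta_S$-diameters of the two sets $\{p_r^\pm:r\in[k,k+1],\ r\le h\}$. We set $Y_k=0$ if $h<k$.

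\begin{lmm}\label{lem:apriori}
\emph{(i)} Under any $\P_u$ or $\P^v$, and for $r,x\ge0$, the number of open leaves of level at least $-r$ exceeds $C(1+r+x)$ with probability at most $e^{-x}$.

\emph{(ii)} Uniformly over $\mathcal P$, we have $\E[Y_k^6]\le C(k+2)^{-2}$.
\end{lmm}

\begin{proof}
We reveal the tree along its contour, forward for $p^+$ and backward for $p^-$. When a branch point is reached, the tree above it has law $\P^v$ given the past. Call the branch point \emph{lucky} if that tree has depth at least $5$ and at most $k_0$ branch points. By (R), for $k_0$ large this has probability bounded below. Luck is decided within the next $k_0+1$ branch points. So if branch points are selected on arrival, every $(k_0+1)$-th selected one is a new trial with success probability bounded below.

For (i), explore backward and select the branch points whose label is at most $2$ above the current minimum of $X$. The parent of each open leaf is selected. Each success lowers the minimum by at least $1$ before the next trial. The number in question is thus dominated by a constant times a sum of $\lceil r\rceil+1$ independent geometric variables.

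For (ii), select the branch points of label at most $2-k$, until $X$ passes below $-k-1$. Let $N_k$ be their number. One success ends the selection, so Lemma~\ref{lem:tail} gives
\[
\P(N_k\ge i)\le Ce^{-i/C}\,\P(h\ge k-2)\le Ce^{-i/C}(k+2)^{-2},\qquad i\ge1.
\]
There are at most $2N_k+2$ points $p_r^-$ with $r\in[k,k+1]$, which settles the sign $-$. For the sign $+$ in case (V), the diameter is at most $K$.

For the sign $+$ in case (D), the points $p_r^+$ lie on the root edge or on edges entered from selected branch points. Each such edge is covered by the faces met during the second passage along it. Their number is at most one plus the number of open leaves of nonnegative level in the tree above the edge. By (i), it has an exponential tail given the past. Minkowski's inequality over these at most $2N_k+1$ edges concludes the proof.
\end{proof}

For contour times $s<t\le s+N-1$, let $d^\circ(s,t)=X(s)+X(t)-2\inf_{[s,t]}X$.

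\begin{lmm}\label{lem:tight}
With probability tending to $1$, for all such $s$ and $t$,
\begin{equation}\label{eq:tight}
\delta(p(s),p(t))\le C\big(d^\circ(s,t)+\log n\big).
\end{equation}
The same bound holds for $\delta_S$, simultaneously for all sides $S$ whose contour contains $[s,t]$, after adding a term $\delta_S(p_a^+,p_b^+)$ with $0\le b-a\le d^\circ(s,t)$.
\end{lmm}

\begin{proof}
Root the balanced tree at each leaf in turn and apply Lemma~\ref{lem:apriori}(i) with $x=5\log n$ and all integers $r\le n$. The conditioning costs a factor $O(n^{3/2})$, so all these bounds hold with high probability.

Let the infimum of $X$ on $[s,t]$ be reached at $u$, which is $t$ or the time of a leaf. Consider the leaves visited in $(s,t]$ that have not landed by time $t$. Consecutive ones share a face, and $p(t)$ is on the face of the last one. Rooting at that last one bounds their number, and gives
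\begin{equation}\label{eq:chain}
\delta_S(p(u),p(t))\le C\big(X(t)-X(u-)+\log n\big),
\end{equation}
and likewise for $\delta$.

Let $u'\le s$ be the time of the last leaf with level below $X(u-)$. This level is at least $X(u-)-1$, and $u-u'\le N-1$. Applying \eqref{eq:chain} to $[u',s]$ and $[u',u]$ proves \eqref{eq:tight}. This also works for $\delta_S$ if $u'$ is in the contour of $S$. Otherwise, let $u'$ be the time of the infimum of $X$ between the start of $S$ and $s$. Then $p(u')$ and $p(u)$ are points $p_a^+$ and $p_b^+$ as in the statement.
\end{proof}

Set $\delta_n(s,t)=\delta(p_n(s),p_n(t))/(\beta n^{1/4})$. By \eqref{eq:snake} and \eqref{eq:tight}, every sequence of integers has a subsequence along which
\begin{equation}\label{eq:subseq}
(\ee_n,Z_n,\delta_n)\longrightarrow(\ee,Z,D)\qquad\text{uniformly, in law,}
\end{equation}
for a continuous pseudo-metric $D\le CD^\circ$. Two distinct times $s\sim t$ are limits of the two visits to a node. So $D$ vanishes on $\sim$, and $D\le CD^*$.

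The lowest leaf of a period is on $O$, and the labels of the faces are exchangeable. The distance between two uniform faces thus has asymptotically the law of the distance from a uniform face to that leaf. Therefore
\begin{equation}\label{eq:reroot}
D(U_1,U_2)\overset{(d)}=D(U_1,s_*).
\end{equation}
With (B3), this gives the following form of Le Gall's re-rooting argument.

\begin{lmm}\label{lem:reroot}
Let $c$ be a constant. If $D\le cD^\circ$ and $D(U_1,s_*)=c(Z_{U_1}-Z_*)$ almost surely, then $D=cD^*$ almost surely.
\end{lmm}

\begin{proof}
We have $D\le cD^*$. By \eqref{eq:reroot}, (B1) and (B3), the variables $D(U_1,U_2)$ and $cD^*(U_1,U_2)$ have the same law. They are thus equal, and we conclude by continuity.
\end{proof}

\section{The case of the angle metric}\label{sec:angle}

We first show that short cycles rarely separate two given faces.

\begin{lmm}\label{lem:cycles}
For each $L$, the expected number of simple cycles of $M_n$ with length at most $L$ that separate the faces $1$ and $n$ is bounded in $n$.
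\end{lmm}

\begin{proof}
Let $V_k(x)$ be the volume of the maps defined as in Section~\ref{sec:model}, with $k$ faces, except that the last face has perimeter $x\ge1$. By \cite[Corollary~2]{Bud}, $V_k(x)$ is $2^{2-k}(2\pi)^{6-2k}$ times the Weil--Petersson volume of spheres with $k-1$ cusps and one boundary of length $b=2\pi\sqrt{x^2-1}$. This last volume is at most $e^{b/2}$ times its value at $b=0$ \cite[Section~3]{Mir}. So $V_k(x)\le C_LV_k(1)$ for $x\le L$. By Proposition~\ref{prp:bij} and Section~\ref{sec:enc}, $V_k(1)$ is of order $(k-2)!\,a^kk^{-3/2}$ for a constant $a$.

Cut along a cycle of length $x$ that does not bound a face. This gives two such maps and a twist parameter in $[0,x)$, and the measure \eqref{eq:measure} factorizes. The expectation is therefore at most
\[
2+C\sum_{k=2}^{n-2}\binom{n-2}{k-1}\int_1^L\frac{xV_{k+1}(x)V_{n-k+1}(x)}{V_n(1)}\,\dd x\le2+C_L\sum_{k=2}^{n-2}\Big(\frac n{k(n-k)}\Big)^{3/2},
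\]
which is bounded.
\end{proof}

\begin{prp}\label{prp:angle}
For $\delta=d$, every limit in \eqref{eq:subseq} satisfies $D=D^*$.
\end{prp}

\begin{proof}
The points visited at the records after $s$ form a path in $M_n$ that ends on $O$. Length along it equals the decrease of $X$. The path is simple, since a later visit to the same point of the tree has a larger value of $X$. The paths started at $s$ and $t$ meet at level $\inf_{[s,t]}X$, unless both end on $O$ at or above that level. So $d(p(s),p(t))\le d^\circ(s,t)+1$, and $D\le D^\circ$.

Start such a path at leaf $1$. Let $\gamma$ be its part from the next vertex $p$, which is on face $1$, to its end $q\in O$. Up to $O(1)$, $|\gamma|$ is the level of leaf $1$ minus the minimum of $X$ over a period. By Lemma~\ref{lem:reroot} and exchangeability of the leaves, it suffices to prove that $d(p,O)\ge|\gamma|-o(n^{1/4})$ in probability.

Call the side of $\gamma$ along which the contour runs its \emph{free side}. Every third half-edge on the free side is a leaf that landed there, so it has angle $0$.

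Let $Q$ be a shortest path from $p$ to $O$, extended along $O$ to $q$ by at most $1/2$. It consists of edges of $\gamma$ and of excursions away from $\gamma$. An excursion $Q'$ forms a simple cycle $\Gamma$ with the arc $\gamma'$ of $\gamma$ between its ends. We apply Lemma~\ref{lem:GB} to it.
\begin{itemize}
\item If the inside of $\Gamma$ is not on the free side of $\gamma'$, then $|\gamma'|+|Q'|-1\ge2|\gamma'|-1$. So $|\gamma'|\le|Q'|$.
\item If it is on the free side, the intermediate vertices of $\gamma'$ contribute nothing to $|\Gamma|-1$. Those of $Q'$ contribute at most $2|Q'|-1+\alpha+\alpha'$, where $\alpha,\alpha'$ are the end angles of the part of $Q'$ off $O$. The two common ends contribute at most $1$ each. So $|\gamma'|\le|Q'|+4$.
\item In the second case, suppose also that $\gamma$ continues outside $\Gamma$ at both ends of $\gamma'$. Then the common ends contribute nothing. Moreover $Q'$ leaves and returns on the free side, so $\alpha=\alpha'=0$. Hence $|\gamma'|\le|Q'|$ again.
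\end{itemize}
Apart from the first and last excursions, a loss can thus occur only if $\Gamma$ surrounds $p$. Let $W$ be the number of such excursions. The arcs $\gamma'$ and the common edges cover $\gamma$, so $|\gamma|\le|Q|+4W+8$.

At most $(|\gamma|+1)/L$ excursions are longer than $L$. The others counted by $W$ give distinct cycles of length at most $2L+4$ that separate the faces $1$ and $n$. By Lemma~\ref{lem:cycles}, their number is tight. Since $|\gamma|/n^{1/4}$ is tight and $L$ is arbitrary, $W=o(n^{1/4})$ in probability.
\end{proof}

\section{A law of large numbers for slices}\label{sec:lln}

We return to a general $\delta$. Given a constant $c$, say that $S$ is \emph{$\eps$-good} if
\begin{gather}
\delta_S(p_a^\pm,p_b^\pm)\le c(b-a)+\eps h\qquad\text{for }-1\le a\le b\le h\text{ and both signs},\label{eq:up}\\
\delta_S(p^\pm_{-1},p^\pm_h)\ge(c-\eps)h.\label{eq:low}
\end{gather}

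\begin{prp}\label{prp:lln}
There is a constant $c\in[0,\infty)$ such that, for every $\eps>0$,
\[
\P_{1/2}(h\ge r,\ S\text{ is not $\eps$-good})=o(r^{-2}).
\]
\end{prp}

We fix a sign, drop it from the notation, and find a constant $c$ that works for this sign. This is enough. Indeed, $c$ is then the limit in probability, given $h\ge r$, of $\delta_S(p_{-1},p_h)/h$, and this ratio does not depend on the sign.

Explore the tree in the direction given by the sign. Let $\mathcal F_b$ be the information revealed when $X$ first reaches $-b$; it is the whole tree if $h<b$. Let $L\ge2$ and $a>L+1$. On $\{h\ge a\}$, let $S(a,L)$ be the tree above the first branch point of label at most $L-a$ on the way from the root to $p_a$.

The trees above the first branch points of label at most $L-a$ are conditionally independent, with laws $\P^v$. None of them has been entered when $X$ first reaches $L+1-a$, and $S(a,L)$ is the first of them to reach $-a$. This gives the following.
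\begin{itemize}
\item[(S)] Given $\mathcal F_{a-L-1}$ and $h\ge a$, the law of $S(a,L)$ is a mixture of the laws $\P^v(\,\cdot\mid h\ge a')$ with $a'\in[L-1,L]$. Its record points from depth $a'$ on are record points of $S$, starting with $p_a$.
\end{itemize}

For integers $R\ge1$ and $L\ge2$, define
\[
\kappa(R,L)=\frac1R\sup_v\sup_{a\in[L-1,L]}\E^v\big[\delta_S(p_a,p_{(a+R)\wedge h})\mid h\ge a\big],\qquad c=\liminf_{L/R\to\infty}\kappa(R,L).
\]
H\"older's inequality and Lemmas~\ref{lem:tail} and~\ref{lem:apriori} give $\E[Y_k]\le C(k+2)^{-2}$. Hence $c<\infty$.

\begin{clm}\label{clm:up}
Uniformly over $\mathcal P$, the probability that $h\ge r$ and \eqref{eq:up} fails is $o(r^{-2})$.
\end{clm}

\begin{proof}
Fix $\eps>0$. We choose $\eta$, then $A$, then $(R,L)$. By Minkowski's inequality, the sum $\sum_{k\le2\eta r}Y_k$ has sixth moment at most $C(\eta r)^4$. So for $\eta$ small, outside an event of probability $\eps r^{-2}$, this sum is at most $\eps r$ and $h\le r/\eta$.

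Consider the indices $i$ with $\eta r\le iR\le r/\eta$, and let $B_i=\sum_{iR\le k<(i+1)R}Y_k$. Then $\E[B_i^6]\le CR^6(\eta r)^{-2}$, so that
\[
\E\sum_iB_i\mathbf 1_{\{B_i>AR\}}\le C\eta^{-3}A^{-5}r^{-1}.
\]
For $A$ large, independently of $R$, this sum is at most $\eps r$ outside an event of probability $\eps r^{-2}$.

By Lemma~\ref{lem:tail}, we can choose $R$, $L$ and $L'$ such that $\kappa(R,L)\le c+\eps$ and
\[
\P^v(a'+R\le h\le a'+L'\mid h\ge a')\ge1-\eps/A\qquad\text{for all $v$ and all }a'\in[L-1,L].
\]
Define $W_i=0$ if $h<iR$. If $h\ge iR$ and the lowest level of $S_i=S(iR,L)$ lies in $[-iR-L',-iR-R]$, let
\[
W_i=\delta_{S_i}(p_{iR},p_{(i+1)R})\wedge AR.
\]
Otherwise let $W_i=AR$. By (M), whenever $h\ge(i+1)R$,
\[
\delta_S(p_{iR},p_{(i+1)R})\le W_i+B_i\mathbf 1_{\{B_i>AR\}}.
\]
The variable $W_i$ is bounded and $\mathcal F_{iR+L'+1}$-measurable. By (S), its conditional mean given $\mathcal F_{iR-L-1}$ is at most $(c+2\eps)R$. Split the indices into finitely many residue classes and apply Azuma's inequality to each. Outside an event of probability exponentially small in $r$, we get
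\[
\sum_{i\in I}W_i\le(c+2\eps)R\,|I|+\eps r\qquad\text{for all intervals }I.
\]
The two incomplete blocks at the ends of $[a,b]$ cost at most $AR+\eps r$ each. So \eqref{eq:up} holds with $C\eps$ in place of $\eps$ on $\{h\ge r\}$, outside an event of probability $3\eps r^{-2}$. Since $\eps$ is arbitrary, the claim follows.
\end{proof}

For the lower bound, we show that slices containing a shortcut would occur along the boundary of a much larger slice often enough to lower $c$.

\begin{clm}
Under $\P_{1/2}$, the probability that $h\ge r$ and \eqref{eq:low} fails is $o(r^{-2})$.
\end{clm}

\begin{proof}
Suppose not. By Lemma~\ref{lem:tail} and Claim~\ref{clm:up}, there are $\Lambda,q>0$ and a sequence $r\to\infty$ along which the following event $E_r$ has probability at least $qr^{-2}$: we have $r\le h\le\Lambda r$, the bound \eqref{eq:low} fails, and \eqref{eq:up} holds with an error $o(r)$.

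Let $R=\lceil\Lambda r\rceil$ and $\eta=\eps/(4c+4)$. Fix a large integer $m$, let $a\in[mR-1,mR]$, and work under $\P^v(\,\cdot\mid h\ge a)$. Consider the event that $S(a,\lceil\eta r\rceil)$ is as in (R), and that the tree $S'$ above its half-point belongs to $E_r$. By (S) and Lemma~\ref{lem:tail}, its probability is at least some $q'>0$ that does not depend on $m$, $v$, $a$ or $r$.

On this event, $p_a$ is a record point of $S'$ at depth $\eta r+O(1)$. The lowest leaf of $S'$ is $p_b$, where $b-a=h(S')-\eta r+O(1)\le R$. Go from $p_a$ to the root of $S'$, and then take the shortcut. By (M), for $r$ large,
\[
\delta_S(p_a,p_b)\le c\eta r+(c-\eps)h(S')+o(r)\le c(b-a)-\eps r/3 .
\]
By Claim~\ref{clm:up}, with conditional probability tending to $1$, the bound \eqref{eq:up} holds in $S$ with an error $o(r)$. The variable $\delta_S(p_a,p_{(a+R)\wedge h})/R$ is then at most $c+o(1)$, and it is at most $c-\eps/(3\Lambda)+o(1)$ on the above event. Its sixth moment is bounded by Lemma~\ref{lem:apriori}. Hence
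\[
\limsup_r\kappa(R,mR)\le c-\frac{q'\eps}{3\Lambda}
\]
for every large $m$. This contradicts the definition of $c$.
\end{proof}

This proves Proposition~\ref{prp:lln}.

\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:vor}}\label{sec:proof}

\subsection{Good sides in the uniform tree}

\begin{lmm}\label{lem:good}
Fix $\eps>0$. Consider the sides of half-points of the uniform balanced tree that have at most $(1-\eps)N$ leaves and depth at least $\eps n^{1/4}$. The expected number of them that are not $\eps$-good is $o(\sqrt n)$.
\end{lmm}

\begin{proof}
A tree with a distinguished side of a half-point is an ordered pair of trees of root type $1/2$, and Lebesgue measure factorizes. Rooted trees with $k$ leaves have volume of order $z_c^{-k}k^{-3/2}$. Unrooted trees with $N$ unlabeled leaves have volume of order $z_c^{-N}N^{-5/2}$. The expectation is therefore at most $C\eps^{-3/2}N\,\P_{1/2}(h\ge\eps n^{1/4},\ S\text{ not $\eps$-good})$, and Proposition~\ref{prp:lln} applies.
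\end{proof}

The lemma remains true for a sequence $\eps_n\to0$ that decreases slowly enough. Take a subsequence along which \eqref{eq:subseq} holds jointly for $\delta$ and $d$. By Skorokhod's theorem and a further extraction, we may assume that almost surely these convergences hold, the bounds of Lemma~\ref{lem:tight} hold for large $n$, and the number in Lemma~\ref{lem:good} with $\eps=\eps_n$ is $o(\sqrt n)$. Let $D$ be the limit for $\delta$. Since $d\le K\delta$, Proposition~\ref{prp:angle} gives
\begin{equation}\label{eq:bilip}
D^*/K\le D\le CD^*.
\end{equation}
In particular, $D$ is a metric on $\mathbf S$. From here on, distances and levels are divided by $\beta n^{1/4}$.

Let $s\sim t$ be distinct times, so that $[s,t]$ codes a side of the continuum tree. One of the arcs $[s,t]$ and $[t,s]$ codes a single branch at their common point. Any short segment of that branch near this point carries order $\sqrt n$ nodes. The two sides of these nodes contain a positive fraction of the leaves and have macroscopic depth, by (B2). Almost all of these nodes therefore have two $\eps_n$-good sides. A diagonal argument gives the following.
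\begin{itemize}
\item[(G)] There are half-points with two $\eps_n$-good sides, whose contour arcs converge to $[s,t]$ and $[t,s]$.
\end{itemize}
Suppose that the arc of a good side $S_n$ converges to $[s,t]$. Its points $p^+$ converge to the points $\gamma_s(x)$, and its points $p^-$ to the points $\gamma_t(x)$, for $x\ge\min_{[s,t]}Z$. These are all the limit points of $\partial S_n$. By Lemma~\ref{lem:tight} and \eqref{eq:up}, we also have
\begin{equation}\label{eq:equi}
\delta_{S_n}\le Cd^\circ+o(1)\qquad\text{on the contour of }S_n.
\end{equation}

\subsection{Identification of the limit}

Call $s$ a \emph{double time} if its class for $\sim$ has exactly two elements. Double times are dense.

\begin{lmm}\label{lem:upper}
We have $D\le cD^\circ$. In particular, $c>0$.
\end{lmm}

\begin{proof}
Let $s$ be a double time. Apply (G) and \eqref{eq:up} to the side that contains $s_*$. We get $D(\gamma_s(x),\gamma_s(y))\le c|x-y|$ for all $x,y\in[Z_*,Z_s]$. For two double times $s$ and $t$, the paths $\gamma_s$ and $\gamma_t$ meet at level $\max(\min_{[s,t]}Z,\min_{[t,s]}Z)$. So $D(s,t)\le cD^\circ(s,t)$, and this extends by continuity. Positivity of $c$ follows from \eqref{eq:bilip}.
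\end{proof}

The next lemma excludes local shortcuts, including those that use both sides of $\gamma_s$.

\begin{lmm}\label{lem:local}
Let $x\in(Z_*,Z_s)$, and suppose that $x$ is not the value of a local minimum of $Z$. Then $D(\gamma_s(y),\gamma_s(y'))=c|y-y'|$ for all $y,y'$ in a neighborhood of $x$.
\end{lmm}

\begin{proof}
Let $t^-$ and $t^+$ be the last time before $s$ and the first time after $s$ at which $Z=x$. Then $Z$ takes values below $x$ immediately before $t^-$ and immediately after $t^+$. By (B2), these are the only two times that project to $\gamma_s(x)$, and $t^-,t^+,s_*$ are distinct leaf times. The branch point between these three leaves is visited at times $t_1,t_2,t_3$, in the cyclic order
\[
t_1<t^-<t_2<t^+<t_3<s_*.
\]
By (G), choose good sides $S_n$ and $S_n'$ such that the arc of $S_n$ converges to $[t_1,t_3]$, and the arc of $S'_n$ converges to whichever of $[t_1,t_2]$ and $[t_2,t_3]$ has the lower minimum of $Z$. Two sides are nested, are disjoint, or cover the tree, so $S_n'\subset S_n$ for large $n$. By \eqref{eq:equi}, their roots are at $\delta_{S_n}$-distance $o(1)$, and so are their lowest leaves.

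For $y>y'$ close to $x$, the points $\gamma_s(y)$ and $\gamma_s(y')$ are limits of record points $q_n$ and $q_n'$ of $S_n'$. Go from the root of $S_n$ to its lowest leaf through $q_n$ and $q_n'$. We bound the first and last parts by \eqref{eq:up} for $S_n'$ and (M), and compare with \eqref{eq:low} for $S_n$. This gives
\[
\delta_{S_n}(q_n,q_n')\ge c(y-y')-o(1).
\]
Neither $t^-$ nor $t^+$ is a time of running minimum of $Z$, forward from $t_1$ or backward from $t_3$. So $\gamma_s(x)$ is at positive $D$-distance from the limit of $\partial S_n$. If $y$ and $y'$ are close enough to $x$, a $\delta$-geodesic from $q_n$ to $q_n'$ therefore avoids $\partial S_n$ for large $n$. By (L), the last bound then holds for $\delta$. The opposite inequality is Lemma~\ref{lem:upper}.
\end{proof}

\begin{lmm}\label{lem:lower}
For every $s$, we have $D(s,s_*)=c(Z_s-Z_*)$.
\end{lmm}

\begin{proof}
We only need the lower bound, and we may assume that $s$ is a double time, with $s\sim t$ and $t\ne s$. Let $\Gamma$ be the union of the images of $\gamma_s$ and $\gamma_t$. Let $E\subset[Z_*,Z_s]$ consist of the two endpoints, the level at which these paths merge, and the levels at which the conclusion of Lemma~\ref{lem:local} fails for one of them. The set $E$ is compact and countable. So the measure of its $\eps$-neighborhood $E^\eps$ tends to $0$ with $\eps$.

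Fix $\eps>0$. By compactness and \eqref{eq:bilip}, there is $\eta>0$ with the following property. If two points of $\Gamma$ are at $D$-distance at most $\eta$, then either their distance is $c$ times the difference of their levels, or the interval between their levels lies in $E^\eps$.

Take the two good sides $S_n$ and $\bar S_n$ given by (G) for $s\sim t$, and let $\Gamma_n=\partial S_n\cup\partial\bar S_n\cup O$. All its limit points are in $\Gamma$. Follow a $\delta$-geodesic from the half-point to the lowest leaf. From a visit to $\Gamma_n$, make a \emph{short move} to the last visit within length $\eta$, and then a \emph{long move} to the next visit. The long move may be trivial. Each pair of moves but the last has length at least $\eta$, so the number of moves is bounded. After an extraction, their endpoints converge to points of $\Gamma$.

A long move of non-vanishing length lies in one of the two slices, say $S$, and joins two points $q,q'\in\partial S$, by (L). Go from the root of $S$ to its lowest leaf through $q$ and $q'$, and use \eqref{eq:up} and \eqref{eq:low}. We find that the length of the move is at least $c$ times its drop in level, up to $o(1)$. In the limit, the same is true of each short move whose interval of levels is not contained in $E^\eps$.

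The intervals of levels of the descending moves cover $[Z_*,Z_s]$. Hence
\[
D(s,s_*)\ge c\big(Z_s-Z_*-\mathrm{Leb}(E^\eps)\big),
\]
and we let $\eps\to0$.
\end{proof}

By Lemmas~\ref{lem:reroot}, \ref{lem:upper} and~\ref{lem:lower}, we have $D=cD^*$. The constant $c$ comes from Proposition~\ref{prp:lln} and does not depend on the subsequence. So \eqref{eq:subseq} holds without extraction, jointly for the cases (V) and (D), each with its own constant.

Every point of $M_n$ is within bounded distance of the tree, and the times of the leaves equidistribute. The correspondence that relates $p_n(s)$, or a face containing it, to the projection of $s$ in $\mathbf S$ thus has vanishing distortion after normalization, and it matches $\mu_n$ with $\mu$ asymptotically. This proves both theorems, with $c_\gr$ and $c_w$ equal to $\beta c$ in the respective cases. For $w(\theta)=\theta$, we have $d_w=2\pi d$. Proposition~\ref{prp:angle} and Lemma~\ref{lem:beta} then give $c_w=2\pi\beta=2\pi/\sqrt{3\jj}$. \qed

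\end{document}
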